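\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cB{\mathcal{B}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\fm{\mathfrak{m}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\eps{\varepsilon}
\newcommand\tN{\widetilde{N}}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}
\title[On $L^2$ scattering for the fractional Schr\"odinger equation]
{On $L^2$ scattering for the mass-critical fractional Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
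We study the mass-critical equation $i\partial_tu=(-\Delta)^{\alpha/2}u\pm|u|^{2\alpha/d}u$ with large data in $L^2(\bR^d)$. For $d\geq2$ and $\alpha>2d/(2d-1)$, we prove that radial solutions are global and scatter, at every mass in the defocusing case and below the mass of the ground state in the focusing case. For every real $\alpha>2$, the defocusing result holds in all dimensions without symmetry.
\end{abstract}
\maketitle

\section{Introduction}
For $\alpha>1$, consider the fractional Schr\"odinger equation
\begin{equation}\label{E:NLS}
i\partial_tu=(-\Delta)^{\alpha/2}u+\mu|u|^pu,\qquad u(0)=u_0\in L^2(\bR^d),\qquad p:=\frac{2\alpha}{d},
\end{equation}
which is defocusing for $\mu=1$ and focusing for $\mu=-1$. Its free waves $S(t)f:=e^{-it(-\Delta)^{\alpha/2}}f$ are Fourier extensions from the surface $(\xi,|\xi|^\alpha)$. The equation is mass-critical, since its scaling $u\mapsto\lambda^{d/2}u(\lambda^\alpha t,\lambda x)$ preserves the mass $\|u(t)\|_2^2$. Put $q:=p+2$. A \textit{solution} on an interval $I$ is a function in $C(I;L^2)\cap L^q_{\mathrm{loc}}(I;L^q)$ satisfying Duhamel's formula. A global solution \textit{scatters} if $S(-t)u(t)$ converges in $L^2$ as $t\to\pm\infty$. The energy is
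\[E(f):=\frac12\big\||\nabla|^{\alpha/2}f\big\|_2^2+\frac\mu q\|f\|_q^q.\]
For $d\geq2$, let $m_Q$ be the largest constant in the radial Gagliardo--Nirenberg inequality
\begin{equation}\label{E:GN}
\frac2q\|f\|_q^q\leq\Big(\frac{\|f\|_2^2}{m_Q}\Big)^{\alpha/d}\big\||\nabla|^{\alpha/2}f\big\|_2^2,\qquad f\in H^{\alpha/2}_{\mathrm{rad}}(\bR^d).
\end{equation}
An extremal exists because $H^{\alpha/2}_{\mathrm{rad}}$ embeds compactly in $L^q$. Suitably normalized, it is a radial \textit{ground state} $Q$, with $(-\Delta)^{\alpha/2}Q+Q=|Q|^pQ$ and $\|Q\|_2^2=m_Q$. For $\alpha<2$ this is the ground state of Frank--Lenzmann--Silvestre \cite{FLS}. The focusing solution $e^{it}Q$ does not scatter. The mass-critical scattering problem asks whether all defocusing solutions, and all focusing solutions of mass less than $m_Q$, are global and scatter.

For $\alpha=2$ the answer is yes. The radial case is due to Tao--Visan--Zhang \cite{TVZ07}, Killip--Tao--Visan \cite{KTV} and Killip--Visan--Zhang \cite{KVZ}, and the general case to Dodson \cite{D12,D15,D16a,D16b}. For $\alpha=4$ and $d\geq5$, Pausader--Shao \cite{PS} solved the defocusing problem and the radial focusing problem.

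For $\alpha<2$ the dispersion is weaker and nonlocal, and the Strichartz estimate $\|Sf\|_{L^q_{t,x}}\lesssim\|f\|_2$ fails for general data. Guo--Wang \cite{GW} recovered it for radial data when $\alpha\geq2d/(2d-1)$, and developed the local and small data theory. Cho--Hwang--Kwon--Lee \cite{CHKL} proved a radial profile decomposition and used it to study minimal-mass blowup. Large radial data of finite energy were studied by Guo--Sire--Wang--Zhao \cite{GSWZ} at the energy-critical power and by Sun--Wang--Yao--Zheng \cite{SWYZ} at intercritical powers. For blowup in \eqref{E:NLS}, see \cite{BHL,Dinh,ND}. As far as we know, the large data scattering problem for \eqref{E:NLS} has remained open for every $\alpha<2$.

\textbf{We solve this problem for radial data in the whole range $\alpha>2d/(2d-1)$.}

\begin{thm}\label{T:radial}
Let $d\geq2$ and $\alpha>\frac{2d}{2d-1}$, and let $u_0\in L^2(\bR^d)$ be radial. If $\mu=-1$, assume that $\|u_0\|_2^2<m_Q$. Then \eqref{E:NLS} has a unique global radial solution. This solution scatters, and
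\begin{equation}\label{E:bound}
\|u\|_{L^q(\bR^{1+d})}\leq C(d,\alpha,\|u_0\|_2).
\end{equation}
\end{thm}

The same proof removes the symmetry assumption for all real orders above two.

\begin{thm}\label{T:general}
Let $d\geq1$, $\alpha>2$ and $\mu=1$. Then for every $u_0\in L^2(\bR^d)$, the equation \eqref{E:NLS} has a unique global solution. This solution scatters and satisfies \eqref{E:bound}.
\end{thm}

\begin{rem}
The threshold $m_Q$ is sharp, as $e^{it}Q$ shows. For $1<\alpha<2d/(2d-1)$, the bound \eqref{E:bound} fails even for radial free waves \cite[Theorem 1.2]{GW}. We do not treat the endpoint $\alpha=2d/(2d-1)$, nor nonradial focusing data. The proof covers the orders $\alpha=2$ and $\alpha=4$, but our contribution concerns the other orders, and above all $\alpha<2$.
\end{rem}

Our starting point is the mechanism behind the work of Di--Liu--Yan \cite{DLY} on extremals for the surface $(\xi,|\xi|^\alpha)$ with $\alpha>2$. On each dyadic annulus, $q$ lies strictly above the Stein--Tomas exponent. One can therefore localize to a single annulus, and no frequency translations appear in the profiles. Earlier forms of this noncritical mechanism are in \cite{CHKL,HS,PS}. For radial data it persists down to $2d/(2d-1)$. We use it twice. It first produces a minimal-mass counterexample, in the scheme of Kenig--Merle \cite{KM} and Tao--Visan--Zhang \cite{TVZ08}. It then gives a power gain in the interaction of low and high frequencies, which leads to a long-time Strichartz estimate of the type introduced by Dodson \cite{D12}.

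Two scenarios remain. We exclude a rapid cascade to low frequencies by proving regularity in time; trading space derivatives for time derivatives goes back to Kato \cite{Kato}. In the other scenario we do not prove that the given solution has finite energy. Instead we combine a Morawetz inequality with a version of Dodson's smoothing of the frequency scale \cite{D15}. This yields an invariant measure of finite mean energy on the set of all minimal counterexamples. A virial identity then rules out a typical point of this measure.

Section \ref{S:prelim} collects the linear estimates and the local theory. Section \ref{S:compact} constructs the compact set of minimal-mass solutions. Section \ref{S:scatter} shows that this set is empty, which proves both theorems.

Finally we fix the notation. We write $X\lesssim Y$ for $X\leq CY$, and $L^r(J)$ for $L^r(J\times\bR^d)$. Put $D=-i\nabla$, $\omega(\xi)=|\xi|^\alpha$, $F(z)=|z|^pz$, $\la x\ra=(1+|x|^2)^{1/2}$ and $\delta_hv=v(\cdot-h)-v$ for $h\in\bR^d$. The Fourier transform is unitary. Let $\varphi$ be smooth and radially nonincreasing, equal to $1$ on $|\xi|\leq1$ and to $0$ on $|\xi|\geq2$. The operator $P_{\leq N}=\varphi(D/N)$ has kernel $\phi_N$, and
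\[P_{>N}=1-P_{\leq N},\qquad P_N=P_{\leq2N}-P_{\leq N}=P_{\leq2N}P_{>N}.\]
We abbreviate $v_N=P_Nv$, and so on. Sums over frequencies are dyadic.

\section{Preliminaries}\label{S:prelim}
We treat the two theorems together, as follows.
\begin{itemize}
\item[(R)] For Theorem \ref{T:radial}: $\cH=L^2_{\mathrm{rad}}$, $d_*=2d-1$, and the \textit{symmetries} are the unitary dilations.
\item[(G)] For Theorem \ref{T:general}: $\cH=L^2$, $d_*=d$, and the symmetries are generated by the unitary dilations and the translations.
\end{itemize}
In both cases the hypothesis on $\alpha$ says that
\begin{equation}\label{E:noncritical}
p>4/d_*.
\end{equation}
Solutions take values in $\cH$, and in case (R) forcing terms are radial. Let $\cH_N$ consist of the $f\in\cH$ with Fourier support in $|\xi|\geq N$. Put $m_*=\infty$ if $\mu=1$, and $m_*=m_Q$ if $\mu=-1$.

\subsection{The linear estimates}
\begin{lem}[Strichartz estimates]\label{L:Str}
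If $2\leq r,\ell<\infty$ and $\frac2r+\frac{d_*}\ell<\frac{d_*}2$, then
\[\|SP_Nf\|_{L^r_tL^\ell_x}\lesssim N^{\frac d2-\frac\alpha r-\frac d\ell}\|P_Nf\|_2,\qquad f\in\cH.\]
\end{lem}
In case (R) this is \cite[Theorem 1.5(b)]{GW}. In case (G) it follows from the $|t|^{-d/2}$ decay of the kernel of $S(t)P_1$, from \cite[Theorem 1.2]{KT}, and from Bernstein's inequality and scaling. By \eqref{E:noncritical} we may fix $q_0\in(2+4/d_*,q)$. Since $d/2=(d+\alpha)/q$, we obtain
\begin{equation}\label{E:q0}
\|SP_Nf\|_{L^{q_0}(\bR)}\lesssim N^{-s_0}\|P_Nf\|_2,\qquad s_0:=(d+\alpha)\Big(\frac1{q_0}-\frac1q\Big)>0.
\end{equation}

\begin{lem}[Annular refinement]\label{L:refined}
For $f\in\cH$,
\[\|Sf\|_{L^q(\bR)}^q\lesssim\Big(\sup_NN^{-d/2}\|SP_Nf\|_{L^\infty(\bR)}\Big)^{q-q_0}\|f\|_2^{q_0}\lesssim\|f\|_2^q.\]
\end{lem}
\begin{proof}
We use the level set argument of \cite{GMO}. Call the supremum $\eps$; Bernstein's inequality gives $\eps\lesssim\|f\|_2$. Put $\lambda_K=C\eps K^{d/2}$, with $C$ so large that $\sum_{N<K}|SP_Nf|\leq\lambda_K/2$. Note that $(q-q_0)d/2=s_0q_0$. By Chebyshev's inequality and \eqref{E:q0},
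\[\|Sf\|_{L^q(\bR)}^q\lesssim\sum_K\lambda_K^q\,|\{|Sf|>\lambda_K\}|\lesssim\eps^{q-q_0}\sum_K\Big(\sum_{N\geq K}(K/N)^{s_0}\|P_Nf\|_2\Big)^{q_0}.\]
Young's inequality and $q_0>2$ finish the proof.
\end{proof}

For a right-continuous $v:J\to\cH$, define the quadratic variation norm
\[\|v\|_{V(J)}:=\sup_{t\in J}\|v(t)\|_2+\sup_{t_0<\dots<t_n}\Big(\sum_k\|S(-t_k)v(t_k)-S(-t_{k-1})v(t_{k-1})\|_2^2\Big)^{1/2}.\]
It is invariant under scaling and time translation. Extension by zero from a half-open interval changes it by a bounded factor.

\begin{lem}[Transference and duality]\label{L:V}
Let $\cH'\subset\cH$ be a closed subspace invariant under $S(t)$, and let $v:J\to\cH'$.
\begin{enumerate}
\item[(i)] Let $2<r<\infty$ and let $B\geq0$ be a function on $J\times\bR^d$. If $\iint B|Sf|^r\leq A\|f\|_2^r$ for all $f\in\cH'$, then $\iint B|v|^r\lesssim_rA\|v\|_{V(J)}^r$.
\item[(ii)] If $i\partial_tv=\omega(D)v+G$ with $G\in L^{q'}_{\mathrm{loc}}(J;L^{q'})$, then
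\[\|v\|_{V(J)}\lesssim\inf_{t\in J}\|v(t)\|_2+\sup\Big\{\Big|\int_J\la G,w\ra\dd t\Big|:\ w:J\to\cH',\ \|w\|_{V(J)}\leq1\Big\},\]
where $w$ may be taken compactly supported in time.
\end{enumerate}
\end{lem}
\begin{proof}
Call $\sum_k1_{[t_{k-1},t_k)}Sf_k$ an $r$-atom if $f_k\in\cH'$ and $\sum\|f_k\|_2^r=1$. Part (i) is clear for $r$-atoms. By \cite[Corollary 2.6]{HHK}, $v$ is a combination of $r$-atoms whose coefficients have $\ell^1$ norm $O_r(\|v\|_V)$. For (ii), pair the increments of $S(-t)v(t)$ with the $f_k$ of a $2$-atom, and note that a $2$-atom has $V$ norm at most $3$.
\end{proof}

In particular, with $G$ as in (ii),
\begin{equation}\label{E:inhom}
\|v\|_{L^q(J)}\lesssim\|v\|_{V(J)}\lesssim\inf_{t\in J}\|v(t)\|_2+\|G\|_{L^{q'}(J)}.
\end{equation}

\subsection{The nonlinear estimates}
We have $|F(z)-F(z')|\lesssim(|z|^p+|z'|^p)|z-z'|$ and $(p+1)q'=q$. Hence \eqref{E:inhom} gives the next lemma by the standard contraction and subdivision arguments, as in \cite{GW,TVZ08}.

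\begin{lem}[Local theory and stability]\label{L:local}\leavevmode
\begin{enumerate}
\item[(i)] For $t_*\in[-\infty,\infty]$ and $f\in\cH$, there is a unique maximal solution with $S(-t)u(t)\to f$ as $t\to t_*$. Its mass is constant. There is $\eta_0>0$ such that, if $t_*\in\overline I$ and $\|Sf\|_{L^q(I)}\leq\eta_0$, then $u$ exists on $I$ and $\|u\|_{L^q(I)}\leq2\eta_0$. If $u\in L^q$ up to an endpoint of its lifespan, then that endpoint is infinite and $u$ scatters there.
\item[(ii)] Suppose $i\partial_tv=\omega(D)v+\mu F(v)+e$ on $I\ni t_0$, with $\|v\|_{L^q(I)}\leq A$. If $\eps:=\|u(t_0)-v(t_0)\|_2+\|e\|_{L^{q'}(I)}$ is small in terms of $A$, then the solution $u$ exists on $I$ and $\|u-v\|_{V(I)}\lesssim_A\eps$.
\end{enumerate}
\end{lem}

Two elementary bounds will be used repeatedly. Since $\|\delta_h\phi_{2M}\|_1\lesssim|h|M$, each of the translation-invariant norms $X$ below satisfies
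\begin{equation}\label{E:diff}
\|\delta_hv\|_X\lesssim\|v_{>N}\|_X+\sum_{M<N}|h|M\|v_{>M}\|_X.
\end{equation}
Since $\int\phi_N=1$, we also have
\begin{equation}\label{E:chain}
|P_{>N}F(u)|+|F(u)-F(u_{\leq N})|\lesssim\int|\phi_N(h)|\big(|u|^p+|u(\cdot-h)|^p\big)|\delta_hu|\dd h.
\end{equation}
For the second term on the left, bound it by $|u|^p|u_{>N}|+|u_{>N}|^{p+1}$ and use Jensen's inequality.

\begin{lem}[Energy]\label{L:energy}
Let $u$ be a solution of mass less than $m_*$ on a compact interval $J$, with $u(t_0)\in H^{\alpha/2}$ for some $t_0\in J$. Then $u\in C(J;H^{\alpha/2})$ and $E(u(t))$ is constant. Moreover $\|\delta_hu\|_{L^q(J)}\lesssim_u|h|^s$ for some $s\in(1/2,1)$.
\end{lem}
\begin{proof}
Let $u^K$ solve the equation with nonlinearity $\mu P_{\leq K}F(P_{\leq K}u^K)$ and with $u^K(t_0)=u(t_0)$. This nonlinearity is locally Lipschitz on $L^2$. The solution conserves the mass and $\frac12\||D|^{\alpha/2}u^K\|_2^2+\frac\mu q\|P_{\leq K}u^K\|_q^q$. Hence it is bounded in $H^{\alpha/2}$, where for $\mu=-1$ we use \eqref{E:GN}. Lemma \ref{L:local}(ii) holds uniformly for these equations, and $u$ solves them with an error tending to zero in $L^{q'}(J)$. So $u^K(t)\to u(t)$ in $L^2$, and by interpolation in $L^q$. Thus $E(u(t))\leq E(u(t_0))$, and exchanging the two times gives equality. Continuity in $H^{\alpha/2}$ follows from weak continuity and continuity of the norm.

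Fix $1/2<s<\min\{1,\alpha/2\}$. After subdividing, we may assume that $\|u\|_{L^q(J)}$ is small. By \eqref{E:inhom}--\eqref{E:chain}, the bounded sequence $\beta_N=\|u_{>N}\|_{L^q(J)}$ satisfies
\[\beta_N\leq C_uN^{-s}+C\|u\|_{L^q(J)}^p\sum_{M\leq N}(M/N)\beta_M.\]
Multiply by $N^s$, take the supremum over $N\leq N_1$, absorb the last term, and let $N_1\to\infty$. This gives $\beta_N\lesssim_uN^{-s}$, and \eqref{E:diff} concludes the proof.
\end{proof}

Given a solution $u$, define the weighted norm
\[\|v\|_{W(J)}^2:=\sup_{h\in\bR^d}\int_J\int|u(t,x-h)|^p|v(t,x)|^2\dd x\dd t\leq\|u\|_{L^q(J)}^p\|v\|_{L^q(J)}^2.\]

\begin{lem}[Truncated virial identity]\label{L:virial}
Let $J$ be compact. Let $a$ be a real vector field, continuous and piecewise $C^1$ in $t\in J$ with values in $C_b^\infty(\bR^d)$. For $\xi_0\in\bR^d$, put $A=\frac12\big(a\cdot(D-\xi_0)+(D-\xi_0)\cdot a\big)$ and $w=u_{\leq K}$. Then
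\[\frac{\mathrm d}{\mathrm dt}\la Aw,w\ra=\la(\partial_tA+i[\omega(D),A])w,w\ra+\frac{\mu p}q\int(\dv a)|w|^q\dd x+\mathcal E(t).\]
If $\|\delta_hu\|_{W(J)}\leq\Theta(1+K|h|)$ for all $h$, then
\[\int_J|\mathcal E|\dd t\lesssim\|a\|_\infty K\Theta^2+\Theta\big\|(|\dv a|+|a\cdot\xi_0|)w\big\|_{W(J)}.\]
\end{lem}
\begin{proof}
We have $i\partial_tw=\omega(D)w+\mu F(w)+\mu e$, where $e=P_{\leq K}F(u)-F(w)$. An integration by parts gives the identity, with $\mathcal E=2\mu\operatorname{Im}\la e,Aw\ra$. By \eqref{E:chain} and Cauchy--Schwarz, $\int_J|\mathcal E|\lesssim\Theta\|Aw\|_{W(J)}$. Finally $\nabla w=\int\nabla\phi_K(h)\delta_hu\dd h$, so $\|\nabla w\|_{W(J)}\lesssim K\Theta$.
\end{proof}

\section{The compactness theory}\label{S:compact}
Subsection \ref{SS:profile} shows how to extract one profile and why it decouples from the remainder. Subsection \ref{SS:minimal} applies this to solutions of minimal mass.

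\subsection{Extraction of a profile}\label{SS:profile}
\begin{lem}[Inverse Strichartz estimate]\label{L:inverse}
Let $f_n$ be bounded in $\cH$, with $\inf_n\|Sf_n\|_{L^q(\bR)}>0$. After applying symmetries and passing to a subsequence, there are times $s_n$ such that $S(-s_n)f_n\rightharpoonup\psi\neq0$.
\end{lem}
\begin{proof}
By Lemma \ref{L:refined}, after a dilation we have $|P_1S(-s_n)f_n(y_n)|\geq c>0$ for some $(s_n,y_n)$. In case (G), translate $y_n$ to the origin. In case (R), the radial Sobolev inequality $|P_1f(y)|\lesssim|y|^{-(d-1)/2}\|f\|_2$ shows that $y_n$ is bounded. So we may assume that $y_n$ converges, and then every weak limit is nonzero.
\end{proof}

\begin{lem}[Local vanishing]\label{L:vanish}
Let $w_n$ be global solutions, bounded in mass and in $L^q(\bR)$. If $S(-s_n)w_n(s_n)\rightharpoonup0$ for some times $s_n$, then $w_n\to0$ in $L^r_{\mathrm{loc}}(\bR^{1+d})$ for every $r<q$.
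\end{lem}
\begin{proof}
By \eqref{E:inhom}, $w_n$ is bounded in $V(\bR)$. Then \eqref{E:q0} and Lemma \ref{L:V}(i) give $\|P_{>N}w_n\|_{L^{q_0}(\bR)}\lesssim N^{-s_0}$. By the equation and Bernstein's inequality, the functions $P_{\leq N}w_n$ are bounded and equicontinuous on $\bR^{1+d}$. So every subsequence has a further subsequence along which $w_n\to w\in L^q(\bR)$ in $L^2_{\mathrm{loc}}$ and almost everywhere, and $s_n\to s_*\in[-\infty,\infty]$. Then $F(w_n)\rightharpoonup F(w)$ in $L^{q'}(\bR)$. Passing to the weak limit in Duhamel's formula gives
\[w(t)=-i\mu\int_{s_*}^tS(t-t')F(w(t'))\dd t'.\]
By uniqueness, $w=0$. Interpolation with the $L^q$ bound finishes the proof.
\end{proof}

\subsection{Application to minimal-mass solutions}\label{SS:minimal}
Let $\mathcal L(m)$ be the supremum of $\|u\|_{L^q(I)}$ over all solutions $u$ of mass at most $m$ on all intervals $I$. Put $m_c=\sup\{m:\mathcal L(m)<\infty\}$, which is positive. By Lemma \ref{L:local}, both theorems follow from $m_c\geq m_*$. \textit{From now on we assume that $m_c<m_*$.}

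Stability, applied to the data $f$ and $(1-\eps)f$, shows that $\mathcal L(m_c)=\infty$. Let $U_f$ be the maximal solution with $U_f(0)=f$. Let $\cB$ be the set of $f\in\cH$ of mass $m_c$ such that $U_f$ has infinite $L^q$ norm both for $t>0$ and for $t<0$. This set is invariant under the flow and the symmetries.

\begin{pro}[Precompactness]\label{P:PS}
Let $\|f_n\|_2^2\leq m_c$. Suppose that the $L^q$ norms of $U_{f_n}$ for $t>0$ and for $t<0$ both tend to infinity, the value $\infty$ being allowed. Then, up to symmetries, a subsequence of $f_n$ converges to an element of $\cB$.
\end{pro}
\begin{proof}
We have $\|Sf_n\|_{L^q(\bR)}\geq\eta_0$ for large $n$. By Lemma \ref{L:inverse}, we may write $f_n=S(s_n)(\psi+r_n)$, with $\psi\neq0$, $r_n\rightharpoonup0$ and $s_n\to s_*\in[-\infty,\infty]$. Then $\limsup\|r_n\|_2^2\leq m_c-\|\psi\|_2^2$.

Suppose $\|\psi\|_2^2<m_c$. Let $v$ be the solution with $S(-t)v(t)\to\psi$ as $t\to s_*$, and let $w_n$ be the solution with $w_n(s_n)=S(s_n)r_n$. By the definition of $m_c$, for large $n$ these are global and bounded in $L^q(\bR)$. We have
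\[|F(v+w_n)-F(v)-F(w_n)|\lesssim|v|^p|w_n|+|v||w_n|^p.\]
Approximate $v$ in $L^q$ by bounded functions of compact support. Lemma \ref{L:vanish} then shows that the right side tends to zero in $L^{q'}(\bR)$. Also $(v+w_n)(s_n)-f_n\to0$ in $L^2$. By stability $U_{f_n}$ is bounded in $L^q(\bR)$, a contradiction.

Hence $\|\psi\|_2^2=m_c$ and $r_n\to0$. If $s_*=\pm\infty$, then the $L^q$ norm of $Sf_n$ over $\pm t>0$ tends to zero, which contradicts Lemma \ref{L:local}(i). So $f_n\to S(s_*)\psi$, and this limit lies in $\cB$ by stability.
\end{proof}

Such sequences exist: take solutions of mass at most $m_c$ with large norms, and translate time so as to bisect the norm. Thus $\cB\neq\varnothing$. For $f\neq0$, define $N(f)>0$ and $x(f)\in\bR^d$ by
\[\|e^{\Delta/N(f)^2}f\|_2=\tfrac12\|f\|_2,\qquad\int\arctan\big(N(f)(x-x(f))_k\big)|f(x)|^2\dd x=0\quad(1\leq k\leq d).\]
By strict monotonicity they are well defined and continuous in $f$, and $x(f)=0$ in case (R). The \textit{normalization} $N(f)^{-d/2}f(x(f)+\cdot/N(f))$ is continuous in $f$ and is unchanged when a symmetry is applied to $f$. Therefore
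\[\cK:=\{f\in\cB:N(f)=1,\ x(f)=0\}\]
is a nonempty compact subset of $\cH$. By Lemma \ref{L:local}, there is $\tau>0$ such that $f\mapsto U_f$ is continuous from $\cK$ to $V([0,\tau])$. Let $Tf$ be the normalization of $U_f(\tau)$, and put $y(f)=x(U_f(\tau))$. The maps $T:\cK\to\cK$ and $y:\cK\to\bR^d$ are continuous.

Given $f\in\cK$ and $u=U_f$, put $t_0=0$ and
\[N_j=N(u(t_j)),\quad x_j=x(u(t_j)),\quad t_{j+1}=t_j+\tau N_j^{-\alpha},\quad I_j=[t_j,t_{j+1}].\]
Then
\begin{equation}\label{E:orbit}
u(t,x)=N_j^{d/2}U_{T^jf}\big(N_j^\alpha(t-t_j),N_j(x-x_j)\big)\quad(t\in I_j),\qquad x_{j+1}-x_j=\frac{y(T^jf)}{N_j}.
\end{equation}
Implicit constants may now depend on $\cK$. By compactness and \eqref{E:inhom},
\begin{equation}\label{E:ap}
C_0^{-1}\leq\frac{N_{j+1}}{N_j}\leq C_0,\qquad\|u\|_{L^q(I_j)}\sim\|u\|_{V(I_j)}\sim1,\qquad\lim_{\Lambda\to\infty}\sup_j\|u_{>\Lambda N_j}\|_{V(I_j)}=0.
\end{equation}

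\begin{cor}[Bounded frequency scale]\label{C:bounded}
There is $f\in\cK$ with $N_j\leq1$ for all $j\geq0$.
\end{cor}
\begin{proof}
Take a solution $u$ with data in $\cB$, and compact intervals $J_n$ with $\|u\|_{L^q(J_n)}\to\infty$. Let $s_n$ maximize $N(u(t))$ on $J_n$. After passing to a subsequence, and replacing $u(t)$ by $\overline{u(-t)}$ if necessary, the norm on $J_n\cap[s_n,\infty)$ tends to infinity. We may assume that the normalizations $f_n$ of $u(s_n)$ converge to some $f\in\cK$. We have $N(U_{f_n}(t))\leq1$ on intervals $[0,b_n]$ where the norm of $U_{f_n}$ tends to infinity. If $t>0$ is in the lifespan of $U_f$, stability shows that $b_n>t$ for large $n$ and that $U_{f_n}(t)\to U_f(t)$. Hence $N(U_f(t))\leq1$.
\end{proof}

\section{The $L^2$ scattering}\label{S:scatter}
In Subsections \ref{SS:freq} and \ref{SS:energy}, $u=U_f$ is the solution from Corollary \ref{C:bounded}. Thus $|I_j|\geq\tau$, and the $I_j$ cover $\bR_+=[0,\infty)$. We first control the high frequencies of $u$, and then use $u$ to construct an invariant measure on $\cK$. Subsection \ref{SS:final} derives the contradiction.

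\subsection{Frequency localization}\label{SS:freq}
Fix $\sigma\in(1,4/3)$, with $\sigma<\alpha-1$ in case (G). For $B\geq0$ on $\bR^{1+d}$, define
\[\kappa_N(B):=\sup\iint B(t-s,x-h)|w(t,x)|^2\dd x\dd t.\]
The supremum is over all $(s,h)\in\bR^{1+d}$ and all $w:\bR\to\cH_N$ with $\|w\|_{V(\bR)}\leq1$. This quantity is subadditive in $B$, and H\"older's inequality gives $\kappa_N(B)\lesssim\|B\|_{L^{q/p}(\bR)}$.

\begin{lem}[Low-high gain]\label{L:lowhigh}
There is $\delta>0$ with the following property. Let $M\leq N$, and let $v:J\to\cH$ have Fourier support in $|\xi|\leq4M$. Suppose that $J$ is a union of at most $3(N/M)^\sigma$ intervals, on each of which $\|v\|_V\leq\beta$. Then
\[\kappa_N(1_J|v|^p)\lesssim(M/N)^\delta\beta^p.\]
\end{lem}
\begin{proof}
By scaling and homogeneity, assume $M=\beta=1$. Then $\|v\|_{L^q(J)}^q\lesssim N^\sigma$, so we may assume $N\geq64$. Below, $v$ stands for any space-time translate of $1_Jv$. We first claim that, for some $\delta_0>0$,
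\begin{equation}\label{E:free}
\iint|v|^p|SP_Lg|^2\lesssim L^{-\delta_0}\|g\|_2^2,\qquad g\in\cH,\quad L\geq N/4.
\end{equation}

Suppose $d_*\geq3$. By \eqref{E:noncritical}, we can choose $\ell$ with $\frac1{d_*}<\frac12-\frac1\ell<\min\{\frac p4,\frac12\}$. Lemma \ref{L:Str} gives $\|SP_Lg\|_{L^2_tL^\ell_x}^2\lesssim L^{-\delta_0}\|g\|_2^2$, with $\delta_0=\alpha-2d(\frac12-\frac1\ell)>0$. Since $p\ell/(\ell-2)>2$, Bernstein's inequality bounds $|v|^p$ in $L^\infty_tL^{\ell/(\ell-2)}_x$. Now \eqref{E:free} follows from H\"older's inequality.

Otherwise we are in case (G) with $d\leq2$, so $p>2$. For $g_1$ with Fourier support in $|\zeta|\leq4$, Bourgain's bilinear argument \cite{Bou} gives
\[\|Sg_1\,SP_Lg\|_{L^2(\bR)}^2\lesssim L^{1-\alpha}\|g_1\|_2^2\|g\|_2^2.\]
Indeed, split $\widehat{P_Lg}$ into $d$ pieces with $|\xi_k|\geq|\xi|/2$ on the $k$th piece. The map $(\xi,\zeta_k)\mapsto(\xi+\zeta,\omega(\xi)+\omega(\zeta))$ is at most two-to-one and has Jacobian $\sim L^{\alpha-1}$. Apply Plancherel's theorem, and Cauchy--Schwarz in the remaining coordinates of $\zeta$. Since $|Sg_1|\lesssim\|g_1\|_2$, we deduce $\iint|Sg_1|^p|SP_Lg|^2\lesssim L^{1-\alpha}\|g_1\|_2^p\|g\|_2^2$. Apply Lemma \ref{L:V}(i), with $r=p$ and $B=|SP_Lg|^2$, on each of the given intervals. Summing gives \eqref{E:free} with $\delta_0=\alpha-1-\sigma$.

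Summing \eqref{E:free} over $L$ gives $\iint|v|^p|Sg|^2\lesssim N^{-\delta_0}\|g\|_2^2$ for $g\in\cH_N$. For $0<\theta<1$ and $r=2+\theta p$, it follows that
\[\iint|v|^{q-r}|Sg|^r\leq\Big(\iint|v|^p|Sg|^2\Big)^{1-\theta}\Big(\iint|Sg|^q\Big)^\theta\lesssim N^{-\delta_0(1-\theta)}\|g\|_2^r.\]
By Lemma \ref{L:V}(i), this bound passes to every $w:\bR\to\cH_N$ with $\|w\|_V\leq1$. Therefore
\[\iint|v|^p|w|^2\leq\Big(\iint|v|^{q-r}|w|^r\Big)^{2/r}\Big(\iint|v|^q\Big)^{1-2/r}\lesssim N^{-2\delta_0(1-\theta)/r+\sigma(1-2/r)}.\]
The exponent is negative for small $\theta$.
\end{proof}

A \textit{block} is a finite union $J$ of consecutive intervals $I_j$. Put $\Sigma(J)=\sum_{I_j\subset J}N_j^\sigma$.

\begin{pro}[Long-time estimate]\label{P:long}
For every small $\eta>0$, there is $c>0$ with the following property. If $N$ is dyadic and $J$ is a block with $\Sigma(J)\leq cN^\sigma$, then
\[\|u_{>N}\|_{V(J)}\leq\eta,\qquad\kappa_N(1_J|u|^p)\leq\eta^{p/2}.\]
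\end{pro}
\begin{proof}
Implicit constants in this proof do not depend on $\eta$. Choose $\eps\leq1/2$ with $\eps^{\delta/2}\leq\eta^p$ and $\eps^{1-\sigma/2}\leq\eta$. By \eqref{E:ap}, we can choose $c$ so that
\begin{equation}\label{E:choice}
\|u_{>M}\|_{V(I_j)}\leq\eta^2\quad\text{whenever}\quad M\geq\eps c^{-1/\sigma}N_j.
\end{equation}
Call a block $J$ \textit{$N$-short} if $\Sigma(J)\leq cN^\sigma$. Any block $J$ can be cut greedily into pieces that are either $M$-short or single intervals $I_j$, so that no two consecutive pieces form an $M$-short block. The number of pieces is at most
\begin{equation}\label{E:count}
1+2\Sigma(J)/(cM^\sigma).
\end{equation}

We work inside a fixed $[0,t_n]$ and induct on $N$. For small $N$ there are no $N$-short blocks. Let $J$ be $N$-short. For each dyadic $M<N$, cut $J$ as above into at most $3(N/M)^\sigma$ pieces $J'$. The induction hypothesis, \eqref{E:ap} and \eqref{E:choice} give
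\[\kappa_M(1_{J'}|u|^p)\lesssim1,\qquad\|u_{>M}\|_{V(J')}\lesssim\beta_M:=\begin{cases}\eta,&M\geq\eps N,\\1,&M<\eps N.\end{cases}\]
Now $|u|^p\lesssim|u_{>N/2}|^p+\sum_{M<N/2}(N/M)^{\delta/2}|u_M|^p$. Use H\"older's inequality for the first term and Lemma \ref{L:lowhigh} for the others. This yields
\begin{equation}\label{E:kappa}
\kappa_N(1_J|u|^p)\lesssim\eta^p+\sum_{M<N/2}(M/N)^{\delta/2}\beta_M^p\lesssim\eta^p.
\end{equation}
Summing over the pieces gives $\|u_{>M}\|_{W(J)}\lesssim(N/M)^{\sigma/2}\beta_M$. By \eqref{E:diff},
\[\|\delta_hu\|_{W(J)}\lesssim\eta+N|h|\sum_{M<N/2}(M/N)^{1-\sigma/2}\beta_M\lesssim\eta(1+N|h|).\]
Let $w:J\to\cH_N$ with $\|w\|_{V(J)}\leq1$. Then $\|w\|_{W(J)}\lesssim\eta^{p/2}$ by \eqref{E:kappa}. So \eqref{E:chain} gives
\[\Big|\int_J\la P_{>N}F(u),w\ra\dd t\Big|\lesssim\int|\phi_N(h)|\,\|\delta_hu\|_{W(J)}\|w\|_{W(J)}\dd h\lesssim\eta^{1+p/2}.\]
By Lemma \ref{L:V}(ii) and \eqref{E:choice}, $\|u_{>N}\|_{V(J)}\lesssim\eta^2+\eta^{1+p/2}$. Together with \eqref{E:kappa}, this closes the induction for small $\eta$.
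\end{proof}

Apply this with one fixed $\eta$. By \eqref{E:count}, every block $J$ splits into $O(1+M^{-\sigma}\Sigma(J))$ pieces $J'$ with
\begin{equation}\label{E:pieces}
\|u_{>M}\|_{V(J')}+\kappa_M(1_{J'}|u|^p)\lesssim1.
\end{equation}
Hence $\|u_{>M}\|_{W(J)}^2\lesssim1+M^{-\sigma}\Sigma(J)$. Taking $N\sim1/|h|$ in \eqref{E:diff}, we obtain
\begin{equation}\label{E:Wbound}
\|\delta_hu\|_{W(J)}\lesssim1+|h|^{\sigma/2}\Sigma(J)^{1/2}.
\end{equation}

\begin{pro}[No rapid cascade]\label{P:cascade}
We have $\sum_jN_j=\infty$.
\end{pro}
\begin{proof}
Suppose not. Then $\sum_jN_j^\sigma<\infty$, and \eqref{E:ap} gives
\begin{equation}\label{E:escape}
\lim_{t\to\infty}\|u_{>M}(t)\|_2=0\quad\text{for every }M>0.
\end{equation}
In this proof constants may depend on $u$. Put $B=1_{\bR_+}|u|^p$, and for $v$ on $\bR_+\times\bR^d$ define
\[\|v\|_Y^2:=\sup_{(s,h)\in\bR^{1+d}}\int_0^\infty\!\!\int B(t-s,x-h)|v(t,x)|^2\dd x\dd t,\qquad\Delta_sv(t):=v(t+s)-v(t).\]
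The $Y$ norm does not increase under space translations, or under $v\mapsto v(\cdot+s)$ with $s\geq0$. We study $g(s):=\|\Delta_su\|_Y$ for $0<s\leq1$.

\emph{Step 1: $g$ is bounded.} Compare the partition in \eqref{E:pieces} with any time translate of it. The number of pairs of pieces that overlap in positive length is at most twice the number of pieces. Letting $J$ increase to $\bR_+$ and using \eqref{E:diff}, we get
\begin{equation}\label{E:Y1}
\|u_{>M}\|_Y\lesssim1+M^{-\sigma/2},\qquad\|\delta_hu\|_Y\lesssim1+|h|^{\sigma/2}.
\end{equation}
Next let $|G|\leq B'|v|$, where $B'$ is a space-time translate of $B$. Since $|I_j|\geq\tau$, the $L^{q/p}$ norm of $B$ on each unit time interval is $O(1)$. So H\"older's inequality gives, for any function $w$,
\[\|w\|_Y^2\lesssim\sum_{k\geq0}\|w\|_{L^q([k,k+1])}^2,\qquad\sum_{k\geq0}\|G\|_{L^{q'}([k,k+2])}^2\lesssim\|v\|_Y^2.\]
Young's inequality in time and Bernstein's inequality in space now yield
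\begin{equation}\label{E:Y2}
\Big\|\int_t^{t+s}P_{\leq M}G(t')\dd t'\Big\|_Y\lesssim(sM^\alpha)^{2/q}\|v\|_Y.
\end{equation}
The kernel of $\omega(D)P_{\leq M}$ has $L^1$ norm $O(M^\alpha)$. Integrate the equation for $u_M$ over $[t,t+s]$, and use \eqref{E:chain}, \eqref{E:Y1} and \eqref{E:Y2}. For $M<1$ this gives
\[\|\Delta_su_M\|_Y\lesssim(M^\alpha+M^{2\alpha/q})M^{-\sigma/2}.\]
These bounds are summable, because $2\alpha/q=\alpha d/(\alpha+d)\geq2/3>\sigma/2$. Since $\|u_{>1}\|_Y\lesssim1$, the function $g$ is bounded.

\emph{Step 2: H\"older continuity in time.} Given a small $\eta$, Proposition \ref{P:long} and monotone convergence provide $N\geq1$ with $\kappa_N(B)\leq\eta^{p/2}$. The function $v=\Delta_su$ satisfies
\[|i\partial_tv-\omega(D)v|\lesssim\big(B+B(\cdot+s)\big)|v|.\]
By Lemma \ref{L:V}(ii) and \eqref{E:escape},
\begin{equation}\label{E:high}
\|v_{>N}\|_{V(\bR_+)}\lesssim\eta^{p/4}g(s),\qquad\text{and hence}\qquad\|v_{>N}\|_Y\lesssim\eta^{p/2}g(s).
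\end{equation}
For $\Delta_sv_{\leq N}$, we integrate the equation and use \eqref{E:Y2}. Altogether,
\[\|\Delta_s\Delta_su\|_Y\lesssim\big(\eta^{p/2}+sN^\alpha+(sN^\alpha)^{2/q}\big)g(s),\]
with a constant independent of $\eta$, $N$ and $s$. Put $\theta=1/q'\in(1/2,1)$. Fix $\eta$ so small that the right side is at most $(2-2^\theta)g(s)$ for all small $s$. Since $2\Delta_s=\Delta_{2s}-\Delta_s\Delta_s$, we obtain $2^\theta g(s)\leq g(2s)$ for all small $s$. With Step 1, this gives $g(s)\lesssim s^\theta$. By \eqref{E:high},
\[\sup_{t\geq0}\|P_{>N}(u(t+s)-u(t))\|_2\lesssim s^\theta,\qquad0<s\leq1.\]

\emph{Step 3: the energy vanishes.} By the weak $(1,1)$ maximal inequality, each interval $[k,k+1]$ contains a time $r_k$ such that $\|u\|_{L^q([r_k,r_k+s])}^q\lesssim s$ for all $s\leq1$. Then \eqref{E:inhom} gives $\|u(r_k+s)-S(s)u(r_k)\|_2\lesssim s^\theta$. Hence $\|(S(s)-1)u_{>N}(r_k)\|_2\lesssim s^\theta$. Taking $s=(4M)^{-\alpha}$, we find
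\[\|u_M(r_k)\|_2\lesssim M^{-\alpha\theta},\qquad M\geq2N,\]
uniformly in $k$. Since $\theta>1/2$, \eqref{E:escape} and dominated convergence give $\||D|^{\alpha/2}u(r_k)\|_2\to0$. By Lemma \ref{L:energy}, $E(u)=0$. This is impossible for a nonzero function of mass less than $m_*$.
\end{proof}

\subsection{Finite mean energy}\label{SS:energy}
Put $\alpha'=\alpha/(\alpha-1)$, $k=\max\{3,\alpha'+1\}$ and
\[b(z)=\frac z{|z|}\int_0^{|z|}\la r\ra^{-k}\dd r.\]
This is a smooth symbol of order zero. The matrix $\nabla b$ is symmetric, and
\[\la z\ra^{-k}\leq\nabla b(z)\lesssim\la z\ra^{-1},\qquad\nabla b(z)z=\la z\ra^{-k}z.\]
Let $\mathrm{Op}$ denote Weyl quantization, so that $\mathrm{Op}(a\cdot\xi)=\frac12(a\cdot D+D\cdot a)$. For $\rho\geq1$, $\beta\in\bR^d$ and $\gamma\in\bR$, write $z=x/\rho$ and define
\[\mathcal C_{\rho,\beta,\gamma}:=i\rho\big[\omega(D),\mathrm{Op}(b(z)\cdot\xi)\big]-\mathrm{Op}\big(\nabla b(z)(\beta+\gamma z)\cdot\xi\big).\]

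\begin{lem}[Positive commutator]\label{L:comm}
Let $|\beta|\lesssim1$, with $\beta=0$ if $\alpha<2$, and let $|\gamma|\leq\Gamma$ with $\Gamma\geq1$. Then for $w\in H^\infty(\bR^d)$,
\[\la\mathcal C_{\rho,\beta,\gamma}w,w\ra\geq c\big\|\la z\ra^{-k/2}\la D\ra^{\alpha/2}w\big\|_2^2-(C+C_\Gamma|\gamma|)\|w\|_2^2.\]
The constants are independent of $\rho\geq1$, and $c,C>0$ are independent of $\Gamma$.
\end{lem}
\begin{proof}
Choose a smooth radial $\omega_1$ that equals $\omega$ for $|\xi|\geq1$ and satisfies $\nabla\omega_1=\lambda(\xi)\xi$ with $\lambda\sim\la\xi\ra^{\alpha-2}$. The kernel of $(\omega-\omega_1)(D)$ and its gradient are $O(\la x\ra^{-d-\alpha})$. They have finite first moments, since $\alpha>1$. Thus the commutator of $(\omega-\omega_1)(D)$ with $\mathrm{Op}(b(z)\cdot\xi)$ has norm $O(1/\rho)$ on $L^2$. So we may replace $\omega$ by $\omega_1$.

We use the Weyl calculus \cite[Section 18.5]{Hor} for the metric $\rho^{-2}\la z\ra^{-2}\mathrm dx^2+\la\xi\ra^{-2}\mathrm d\xi^2$. It is slowly varying and temperate uniformly in $\rho\geq1$, with Planck function $\hbar=(\rho\la z\ra\la\xi\ra)^{-1}\leq1$. Write $\mathsf S(\cdot)$ for its symbol classes. The Fefferman--Phong inequality states that a nonnegative symbol in $\mathsf S(\hbar^{-2})$ has a quantization that is bounded below. The bound depends only on finitely many seminorms and on the constants of the metric; see \cite[Theorem 18.6.8]{Hor} and \cite[Section 2.5]{Ler}. Put
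\[\fm=\la z\ra^{-1}\la\xi\ra^\alpha,\qquad\fm_1=\la z\ra^{-k}\la\xi\ra^\alpha,\qquad\|w\|_*=\big\|\la z\ra^{-3/2}\la D\ra^{\alpha/2-1}w\big\|_2.\]
Let $\mathcal G=\la D\ra^{1-\alpha/2}\rho\la z\ra^{3/2}$. For $P\in\mathsf S(\fm)$, the symbol of $\mathcal G^*\mathrm{Op}(P)\mathcal G$ is $P/(\fm\hbar^2)$ modulo $\mathsf S(1)$, because the first order terms cancel. Hence
\begin{equation}\label{E:FP}
\la\mathrm{Op}(P)w,w\ra\geq-C\|w\|_*^2\quad\text{if }0\leq P\in\mathsf S(\fm).
\end{equation}
The same conjugation shows that a symbol in $\mathsf S(\fm\hbar^2)$ contributes $O(\|w\|_*^2)$.

Modulo $\mathsf S(\fm\hbar^2)$, the operator $i\rho[\omega_1(D),\mathrm{Op}(b(z)\cdot\xi)]$ has symbol $P_0=\lambda\,\xi\cdot\nabla b(z)\xi$, and $\la D\ra^{\alpha/2}\la z\ra^{-k}\la D\ra^{\alpha/2}$ has symbol $\fm_1$. Fix $c>0$ with $P_0\geq4c\,\fm_1$ for $|\xi|\geq1$. If $\beta\neq0$ then $\lambda\gtrsim1$, so the Cauchy--Schwarz and Young inequalities give
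\[|\nabla b(z)\beta\cdot\xi|\leq\tfrac14P_0+C\la z\ra^{-1},\qquad|\gamma\nabla b(z)z\cdot\xi|\leq c\,\fm_1+C_\Gamma\la z\ra^{\alpha'-k}.\]
Since $\alpha'-k\leq-1$, the symbol
\[P=P_0-\nabla b(z)(\beta+\gamma z)\cdot\xi-2c\,\fm_1+C_\Gamma\la z\ra^{-1}\]
is nonnegative for a suitable $C_\Gamma$. It is bounded in $\mathsf S(\fm)$ uniformly in $\rho$. Thus \eqref{E:FP} gives
\[\la\mathcal C_{\rho,\beta,\gamma}w,w\ra\geq2c\big\|\la z\ra^{-k/2}\la D\ra^{\alpha/2}w\big\|_2^2-C_\Gamma\big(\|w\|_*^2+\|w\|_2^2\big).\]

If $\alpha\leq2$, then $\|w\|_*\leq\|w\|_2$. If $\alpha>2$, then $k=3$. For $\Lambda\geq1$, the kernel of $\la D\ra^{-1}P_{>\Lambda}$ has norm $O(1/\Lambda)$ in $L^1(\la x\ra^{3/2}\mathrm dx)$, so
\[\|w\|_*\lesssim\Lambda^{-1}\big\|\la z\ra^{-3/2}\la D\ra^{\alpha/2}w\big\|_2+\Lambda^{\alpha/2-1}\|w\|_2.\]
In both cases $\|w\|_*$ can be absorbed. This proves the inequality with error $C_\Gamma\|w\|_2^2$, and with error $C\|w\|_2^2$ when $\gamma=0$. The left side is affine in $\gamma$. Interpolating between $\gamma=0$ and $\gamma=\pm\Gamma$ gives the stated form.
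\end{proof}

The next lemma is a closed form of the smoothing procedure in \cite{D15}.

\begin{lem}[Smoothed scale]\label{L:smooth}
For each integer $L\geq1$, there is a sequence $\tN_j$ such that:
\begin{enumerate}
\item[(i)] $C_0^{-L}N_j\leq\tN_j\leq N_j$;
\item[(ii)] if $\tN_{j+1}\neq\tN_j$, then $\tN_j\sim\tN_{j+1}\sim N_j$, uniformly in $L$;
\item[(iii)] $\sum_{0\leq j<n}|\tN_{j+1}-\tN_j|\leq2+2Z_n/L$, where $Z_n:=\sum_{0\leq j<n}\tN_j$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $N_i=1$ for $i<0$, and call a set of $L+1$ consecutive integers a window. Let $\tN_j$ be the maximum of $\min_{i\in\Omega}N_i$ over the windows $\Omega$ containing $j$. Part (i) follows from \eqref{E:ap}.

If $\tN_{j+1}<\tN_j$, then an optimal window for $j$ ends at $j$. Shifting it by one gives $\tN_{j+1}\geq\min\{\tN_j,N_{j+1}\}$, so $\tN_{j+1}=N_{j+1}$. The opposite case is symmetric. This proves (ii).

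For $0<\lambda\leq1$, the set $\{j:\tN_j\geq\lambda\}$ is a union of windows. So its indicator function jumps at most $2+\frac2L\#\{0\leq j<n:\tN_j\geq\lambda\}$ times on $\{0,\dots,n\}$. Integration in $\lambda$ gives (iii).
\end{proof}

On $\cK$ we set $E=\infty$ outside $H^{\alpha/2}$. Since $m_c<m_*$, we have $E(g)\sim\||D|^{\alpha/2}g\|_2^2>0$ for $g\in\cK$.

\begin{pro}[Invariant measure]\label{P:measure}
There is a $T$-invariant Borel probability measure $\nu$ on $\cK$ with $\int E\dd\nu<\infty$.
\end{pro}
\begin{proof}
Let $R\geq C_0$, and let $L,K\geq1$ be chosen below. Let $\tN(t)$ and $X(t)$ be affine on each $I_j$, with values $\tN_j$ and $x_j$ at $t_j$. We apply Lemma \ref{L:virial} on $J=[0,t_n]$, with $\xi_0=0$ and
\[a(t,x)=b\big(\tN(t)(x-X(t))/R\big).\]
The boundary terms are $O(K)$. On $I_j$ we have $\tN(t)\sim\tN_j$ and $|\dv a|\lesssim\tN_j/R$. So the term containing $|w|^q$ contributes $O(Z_n/R)$, and $\|(\dv a)w\|_{W(J)}^2\lesssim\sum_{j<n}N_j^2\leq\Sigma(J)$. By \eqref{E:Wbound}, we may take $\Theta\sim1+K^{-\sigma/2}\Sigma(J)^{1/2}$. Since $N_j\leq1$ and $\sigma>1$, we have $\Sigma(J)\leq C_0^LZ_n$. Therefore
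\[\int_J|\mathcal E|\dd t\lesssim K+K^{1-\sigma}C_0^LZ_n.\]

For $t\in I_j$, change variables to $N_j(x-X(t))$. The operator $\partial_tA+i[\omega(D),A]$ becomes $R^{-1}\tN N_j^\alpha\,\mathcal C_{\rho,\beta,\gamma}$, where
\[\rho=\frac{RN_j}{\tN}\geq\frac R{C_0},\qquad\beta=N_j^{1-\alpha}X'=\frac{y(T^jf)}\tau,\qquad\gamma=-\frac{RN_j^{1-\alpha}\tN'}{\tN^2}.\]
In case (R) we have $\beta=0$. By Lemma \ref{L:smooth}(ii), $|\gamma|\lesssim R|\tN_{j+1}-\tN_j|/\tN_j\lesssim R$. Also $N_j|X(t)-x_j|\lesssim1$. So Lemma \ref{L:comm} and \eqref{E:orbit} give
\[R\int_{I_j}\la(\partial_tA+i[\omega(D),A])w,w\ra\dd t\geq c\tN_je_j-C\tN_j-C_R|\tN_{j+1}-\tN_j|,\]
where $C_R$ is independent of $L$ and $K$, and
\[e_j:=\int_0^\tau\!\!\int_{|x|\leq R}\big|\la D\ra^{\alpha/2}P_{\leq K/N_j}U_{T^jf}\big|^2\dd x\dd t.\]
Collecting these bounds and using Lemma \ref{L:smooth}(iii), we obtain
\begin{equation}\label{E:Morawetz}
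\sum_{j<n}\tN_je_j\lesssim Z_n+C_R(1+Z_n/L)+RK+RK^{1-\sigma}C_0^LZ_n.
\end{equation}

For integers $r\geq1$ and $g\in\cK$, put
\[\Phi_r(g):=\int_0^\tau\big\|P_{\leq r}\,\varphi(2x/r)\la D\ra^{\alpha/2}U_g(t)\big\|_2^2\dd t.\]
The operator inside the norm is bounded on $L^2$, so $\Phi_r$ is continuous on $\cK$. Given $R$, choose $L\geq\max\{R,C_R\}$. Then choose $K$ so large that $RK^{1-\sigma}C_0^L\leq1$, and that $\Phi_r(T^jf)\leq2e_j+1$ for all $j$ and all $r\leq R$. The latter is possible by \eqref{E:ap}, since $K/N_j\geq K$. By Proposition \ref{P:cascade}, we may finally choose $n$ with $Z_n\geq RK+L$. Define
\[\nu_R:=Z_n^{-1}\sum_{j<n}\tN_j\,\mathrm{Dirac}(T^jf).\]
By \eqref{E:Morawetz}, $\int\Phi_r\dd\nu_R\leq C$ for all $r\leq R$, with $C$ independent of $r$ and $R$. By Lemma \ref{L:smooth}(iii), $T_*\nu_R-\nu_R$ has total variation $O(1/R)$.

As in the Krylov--Bogolyubov argument, any weak limit $\nu$ of $\nu_R$ as $R\to\infty$ is an invariant probability measure. It satisfies $\int\Phi_r\dd\nu\leq C$ for all $r$. Let $r\to\infty$. Weak lower semicontinuity and Fatou's lemma give
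\[\int_{\cK}\int_0^\tau\|U_g(t)\|_{H^{\alpha/2}}^2\dd t\dd\nu(g)\leq C.\]
Lemma \ref{L:energy} now shows that $\int E\dd\nu<\infty$.
\end{proof}

\subsection{The $L^2$ scattering}\label{SS:final}
It remains to show that the measure in Proposition \ref{P:measure} cannot exist.

\begin{proof}[\textbf{Proof of Theorems \ref{T:radial} and \ref{T:general}}]
Passing to an ergodic component, we may assume that $\nu$ is ergodic and $\int E\dd\nu<\infty$. Then $\nu$ is a Borel probability measure on the separable Hilbert space $H^{\alpha/2}$, and so it is tight there. Hence there are sets $\cK_l\subset\cK$, compact in $H^{\alpha/2}$, with
\[\eps_l:=\int_{\cK\setminus\cK_l}E\dd\nu\to0\quad\text{as }l\to\infty.\]
Choose a new $f\in\cK\cap H^{\alpha/2}$ at which Birkhoff's ergodic theorem holds for the integrable functions $E$, $yE^{1/\alpha}$ and $E1_{\cK\setminus\cK_l}$, for all $l$. Let $u=U_f$, with the notation of \eqref{E:orbit}. Conservation of energy gives $N_j^{-\alpha}=E(T^jf)/E(f)$. Therefore
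\[t_n=\frac\tau{E(f)}\sum_{j<n}E(T^jf),\qquad x_n=E(f)^{-1/\alpha}\sum_{j<n}(yE^{1/\alpha})(T^jf).\]
So $t_n/n$ has a finite positive limit, and $x_n=v_0t_n+o(n)$ for some $v_0\in\bR^d$. Let $\xi_0$ solve $\nabla\omega(\xi_0)=v_0$; in case (R), $v_0=\xi_0=0$. Choose $R_n\to\infty$ with
\[R_n=o(n),\qquad\max_{j\leq n}|x_j-v_0t_j|=o(R_n).\]

Fix a real vector field $\chi(x)=\int e^{ix\cdot\zeta}\vartheta(\zeta)\dd\zeta$ with $\vartheta\in C_c^\infty$ and $\nabla\chi(0)=\mathrm{Id}$. For $R\geq1$ and $z\in\bR^d$, let $A_{R,z}$ be the operator of Lemma \ref{L:virial} for $a=R\chi(x/R+z)$. Put $\Omega(\xi)=\omega(\xi)-v_0\cdot\xi$ and
\[\cQ_{R,z}(w):=\la i[\Omega(D),A_{R,z}]w,w\ra+\frac{\mu p}q\int(\dv\chi)(x/R+z)|w|^q\dd x.\]
With $\xi_\pm=\xi\pm\zeta/(2R)$, the first term equals
\[\iint e^{iz\cdot\zeta}\,iR\big(\Omega(\xi_+)-\Omega(\xi_-)\big)\,\vartheta(\zeta)\cdot(\xi-\xi_0)\,\hat w(\xi_-)\overline{\hat w(\xi_+)}\dd\xi\dd\zeta.\]
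Here $R|\Omega(\xi_+)-\Omega(\xi_-)|\lesssim\la\xi\ra^{\alpha-1}$. Hence the functionals $\cQ_{R,z}$ are uniformly bounded and uniformly Lipschitz on bounded subsets of $H^{\alpha/2}$. As $R\to\infty$ and $z\to0$, they converge pointwise, and therefore uniformly on compact sets, to
\[\cQ(w)=\int(\xi-\xi_0)\cdot\big(\nabla\omega(\xi)-\nabla\omega(\xi_0)\big)|\hat w|^2\dd\xi+\frac{2\alpha\mu}q\|w\|_q^q.\]
The corresponding formula for $A_{R,z}$ itself gives $|\la A_{R,z}w,w\ra|\lesssim R\|w\|_{H^{1/2}}^2$.

Apply Lemma \ref{L:virial} on $[0,t_n]$ with $a=R_n\chi((x-v_0t)/R_n)$, for which $\partial_tA=-i[v_0\cdot D,A]$. By Lemma \ref{L:energy}, we may take $\Theta=C_nK^{-s}$ with $s>1/2$. So the error vanishes as $K\to\infty$. Since $u$ is bounded in $H^{\alpha/2}$, we obtain
\begin{equation}\label{E:upper}
\sum_{j<n}\int_{I_j}\cQ_{R_n,(x_j-v_0t)/R_n}\big(u(t,\cdot+x_j)\big)\dd t=O(R_n)=o(n).
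\end{equation}

We now replace each integrand by $\cQ(u(t))$. Fix $l$. The map $(g,t)\mapsto U_g(t)$ is continuous from $\cK_l\times[0,\tau]$ to $H^{\alpha/2}$, by continuity in $L^2$ and conservation of energy. If $T^jf\in\cK_l$, then $N_j\sim_l1$ and $|I_j|\lesssim_l1$. For such $j<n$ and $t\in I_j$, the functions $u(t,\cdot+x_j)$ thus lie in a fixed compact subset of $H^{\alpha/2}$, and $(x_j-v_0t)/R_n\to0$ uniformly. On these intervals the replacement costs $o(n)$. The other intervals have total length
\[\frac\tau{E(f)}\sum_{j<n}(E1_{\cK\setminus\cK_l})(T^jf)=O(\eps_ln)+o(n),\]
and on them both integrands are bounded independently of $l$. Letting $n\to\infty$ and then $l\to\infty$, we deduce from \eqref{E:upper} that
\[\int_0^{t_n}\cQ(u(t))\dd t=o(n).\]

On the other hand, $\cQ(u(t))\gtrsim\|u(t)\|_q^q$. For $\mu=1$ this follows from the convexity of $\omega$. For $\mu=-1$ we have $\xi_0=0$ and $\cQ=2\alpha E$, so it follows from \eqref{E:GN} and $m_c<m_Q$. By \eqref{E:ap}, $\int_0^{t_n}\cQ(u(t))\dd t\gtrsim n$, which is a contradiction. Hence $m_c\geq m_*$, and both theorems are proved.
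\end{proof}

\end{document}
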